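\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mant}{\mathrm{Mant}}
\newcommand{\Groth}{\mathrm{Groth}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Rapoport--Zink Spaces of EL-Type in Each Degree]{Mantovan's Map for Rapoport--Zink Spaces of EL-Type in Each Degree and for All Admissible Representations}
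\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The map $\Mant_{b,\mu}$ attached to a Rapoport--Zink tower is a double alternating sum of the groups $\Ext^i(H^j_c,\rho)$. Assuming the Harris--Viehmann conjecture, Bertoloni Meli computed it for unramified EL-data and for $\rho$ coming from an essentially square integrable representation. We remove the sum over $j$ together with these hypotheses. For each $j$, and for each graded piece $H$ of the monodromy filtration of $H^j_c$, we give a closed formula for $\sum_i(-1)^i\Ext^i(H,\rho)$ on the whole Grothendieck group of admissible representations. The formula also covers ramified data, inner forms and non-minuscule cocharacters. It implies that the conjectures of Harris and of Harris--Viehmann hold for these spaces in each degree separately.
\end{abstract}

\section{Introduction}

The purpose of this paper is to compute the contribution of an arbitrary admissible representation to each individual $\ell$-adic cohomology group of a Rapoport--Zink tower of EL-type.

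For the alternating sum of the cohomology groups, the supercuspidal contribution is the subject of the Kottwitz conjecture, proved for these spaces by Fargues and Shin \cite{Shi}. Bertoloni Meli \cite{BM} gave a formula in the essentially square integrable case, conditional on the Harris--Viehmann conjecture, and conjectured that it holds in general. Hansen, Kaletha and Weinstein \cite{HKW} treat discrete parameters of general groups, up to a non-elliptic error and without the Weil group. The Harris--Viehmann conjecture is proved in the Hodge--Newton reducible case in \cite{HI,Wu}. Individual degrees were determined by Boyer \cite{Boy} and Dat \cite{Dat} for the Lubin--Tate tower, and in \cite{Han2,Ham,Ngu} for parameters that are supercuspidal or sufficiently generic. The categorical local Langlands conjecture, for which see \cite{HM}, would translate our problem into one about coherent sheaves. We do not use it.

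Our starting point is that a single cohomology group, or any subquotient of it, is finitely generated at each level. Its Euler--Poincar\'e pairing with a representation therefore varies algebraically in families, and it is enough to compute the pairing at a general member of each family of standard modules. Near such a member we split the cohomology of the tower into summands that each lie in one degree, and we control the kernels and images of monodromy on them.

We turn to the precise statements. Fix $\ell\ne p$, put $\Lambda=\overline{\mathbb Q}_\ell$, and choose $\sqrt p\in\Lambda$. Admissible representations are understood to have finite length. Our data are
\begin{enumerate}
\item a finite extension $F/\mathbb Q_p$ and the group $G=\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GL}_n$,
\item a dominant cocharacter $\mu$ of $G$, with reflex field $E$,
\item elements $b,c\in\mathbf B(G)$, with $c$ basic.
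\end{enumerate}
Let $\cE_b$ be the vector bundle of rank $n$ on the Fargues--Fontaine curve of $F$ whose slopes are those of the $F$-isocrystal $b$. Let $J_b$ be the product of the automorphism groups of its isoclinic summands. Let $\mathbb M$ be the space, at infinite level, of modifications $\cE_c\dashrightarrow\cE_b$ bounded by $\mu$. If the weights of $\mu$ are $0$ and $1$, these modifications are injections and $\mathbb M$ is a Rapoport--Zink tower of EL-type. The setting of \cite{BM} is the case where, in addition, $F$ is unramified and $c=1$.

Put $d_\mu=\langle2\rho_G,\mu\rangle$ and $d_b=\langle 2\rho_G,\nu_b\rangle$. Let $\delta_b$ be the modulus character of the parabolic subgroup stabilizing the Harder--Narasimhan filtration of $\cE_b$. The Satake sheaf $\mathrm{IC}_\mu$ is $\Lambda[d_\mu](d_\mu/2)$ for minuscule $\mu$. We normalize the cohomology by
\[
H^j=H_c^{j+d_b}(\mathbb M,\mathrm{IC}_\mu)\otimes\delta_b^{-1/2}.
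\]
This is a representation of $J_b\times J_c\times W_E$ with a nilpotent monodromy operator $N$. Write $\gr_k$ for the graded pieces of the monodromy filtration. We define homomorphisms $\Groth(J_b)\to\Groth(J_c\times W_E)$ by
\[
\Mant^{j,k}(\rho)=\sum_{i}(-1)^i\varinjlim_{K\subset J_c}\Ext^i_{J_b}\big((\gr_{-k}H^j)^K,\rho\big).
\]
The map studied in \cite{BM} is recovered as
\begin{equation}\label{total}
\Mant_{G,b,\mu}(\rho\otimes\delta_b^{1/2})=(-1)^{d_\mu+d_b}\sum_{j,k}(-1)^j\,\Mant^{j,k}(\rho)(-d_\mu/2).
\end{equation}
The main result of that paper, in its notation, is the following.

\begin{theorem}[{\cite[Theorem 3.3.7]{BM}}]\label{BMthm}
Consider an unramified EL-datum and assume the Harris--Viehmann conjecture. If $\pi$ is essentially square integrable, then
\[
\Mant_{G,b,\mu}(\mathrm{Red}_b(\pi))=\sum_{(M_S,\mu_S)\in\mathcal R_{G,b,\mu}}(-1)^{L_{M_S,M_b}}[M_S,\mu_S](\pi).
\]
If Shin's averaging formula holds for all admissible representations, then so does this equality.
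\end{theorem}

To state our formula, decompose $\cE_b=\cF_1\oplus\dots\oplus\cF_r$ into semistable bundles and choose an essentially square integrable representation $\eta_u$ of each $\mathrm{Aut}(\cF_u)$. Let $\rho=\eta_1\times\dots\times\eta_r$ be the normalized parabolic induction to $J_b$. The classes of these representations form a basis of $\Groth(J_b)$.

Let $\varphi$ be the sum of the Weil--Deligne parameters of the $\eta_u$. Write its underlying representation of $W_F$ as a sum of irreducibles $\sigma_1\oplus\dots\oplus\sigma_m$, in which each $\eta_u$ contributes a consecutive \emph{run} $\sigma,\sigma(1),\sigma(2),\dots$. An index $e\in\{1,\dots,m\}$ is an \emph{end} if it is the last index of a run, and a \emph{link} otherwise. Let $s_i$ be the slope of the bundle $\cF_u$ to which $\sigma_i$ belongs, and let $s$ be the slope of $\cE_c$. Put
\[
f_b(e)=\sum_{i\le e}s_i\dim\sigma_i,\qquad f_c(e)=\sum_{i\le e}s\dim\sigma_i .
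\]
Let $L_b$ and $L_c$ be the sets of links at which $f_b$ and $f_c$ are integers.

A \emph{path} is a function $a:\{0,\dots,m\}\to\mathbb Z$ with $a(0)=0$. The torus $\mathbb G_m^m$ that scales the $\sigma_i$ acts on $r_{-\mu}\circ\varphi$. Let $V_a$ be the eigenspace for the character $\prod z_i^{a(i)-a(i-1)}$. We call $a$ \emph{balanced} if $f_b+a=f_c$ at every end. With $\beta(x)=\lfloor x\rfloor+\lceil x\rceil$, we put
\begin{gather*}
w_e(a)=\beta(f_c(e))-\beta(f_b(e))-2a(e),\\
\Theta(a)=\{\text{links }e: w_e(a)>0\},\qquad h(a)=\sum_{e\in\Theta(a)}w_e(a).
\end{gather*}
Let $V_{j,\Theta}$ be the sum of the $V_a$ over balanced $a$ with $h(a)=j$ and $\Theta(a)=\Theta$. It is a Weil--Deligne representation of $W_E$, whose monodromy is that of $r_{-\mu}\circ\varphi$ followed by the projection to $V_{j,\Theta}$.

If a balanced path exists, cut each run at the links in $\Theta\cap L_c$. Each piece is the parameter of an essentially square integrable representation of the automorphism group of a semistable bundle of slope $s$. Form the Langlands quotient of the pieces of each run, and let $\pi_\Theta$ be the normalized induction of these $r$ quotients to $J_c$.

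\begin{theorem}\label{main}
For all $F,n,\mu,b,c$, all $j,k\in\mathbb Z$ and all $\rho=\eta_1\times\dots\times\eta_r$,
\[
\Mant^{j,k}(\rho)=\sum_{\Theta}(-1)^{|\Theta\cap L_b|}\,[\pi_\Theta]\,[\gr_kV_{j,\Theta}].
\]
\end{theorem}

The runs may overlap or coincide, so the theorem determines $\Mant^{j,k}$ on every admissible representation. In \S\ref{harris} we deduce the following graded form of the conjectures of Harris and Harris--Viehmann.

\begin{theorem}\label{HV}
Let $c=1$ and let $\mu$ be minuscule. Let $M\subset G$ and $b'\in\mathbf B(M)$ be the Levi subgroup and basic class given by a decomposition $\cE_b=\bigoplus_u\cF_u$ into semistable bundles. For admissible representations $\rho_u$ of $\mathrm{Aut}(\cF_u)$ and all $j,k$,
\[
\Mant^{j,k}_{G,b,\mu}(\rho_1\times\dots\times\rho_r)=\sum_{\mu'}I^G_M\,\Mant^{j,k}_{M,b',\mu'}(\rho_1\boxtimes\dots\boxtimes\rho_r).
\]
Here $I_M^G$ is normalized induction, $\mu'$ runs over the $M$-dominant conjugates of $\mu$ with $b'\in\mathbf B(M,\mu')$, and $W_E$ permutes the terms as in \cite[\S3.2]{BM}.
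\end{theorem}

Summing over $j$ and $k$, we recover the formula of Theorem \ref{BMthm} unconditionally and for all admissible $\pi$ (Corollary \ref{BMall}).

We do not compute the separate groups $\Ext^i(H^j,\rho)$ for every $\rho$. The proof gives them when the runs are in general position (Remark \ref{separate}). Appendix \ref{examples} shows that Theorems \ref{main} and \ref{HV} become false in general if the sum over $i$ is dropped.

\section{Lattice Path Formalism}

In this section we put Theorem \ref{main} in the form in which it will be proved, and we collect the representation theory that we need.

\subsection{Notation and the Dual Formula}

Uniformizers correspond to geometric Frobenius elements, and $\sigma(1)=\sigma\otimes|\cdot|$. For a set $S$ of links, $\one_S$ denotes its indicator function, viewed as a path.

For a smooth representation $H$ of $J_b\times J_c$, let $\Tor_i(H,\rho)$ be the derived $J_b$-coinvariants of $H\otimes\rho$, and put $\EP(H,\rho)=\sum(-1)^i\Tor_i(H,\rho)$. The contragredient of $\Tor_i(H,\rho)$ is $\varinjlim_K\Ext^i(H^K,\rho^\vee)$.

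\emph{Until the end of \S\ref{cohom} we list each run in decreasing order $\sigma,\sigma(-1),\dots$.} All other definitions are unchanged. Duality exchanges increasing and decreasing runs, so Theorem \ref{main} is equivalent to
\begin{equation}\label{dual}
\EP(\gr_kH^j,\rho)=\sum_\Theta(-1)^{|\Theta\cap L_b|}[\pi_\Theta][\gr_kV_{j,\Theta}].
\end{equation}
In this ordering, the monodromy of $r_{-\mu}\circ\varphi$ is a sum over links of maps $n_e:V_a\to V_{a+\one_e}$.

\subsection{Representations Attached to Chains}

The \emph{parameter} of an irreducible representation of $J_b$ will mean the semisimple representation of $W_F$ underlying its $L$-parameter. A \emph{chain} is a sum $\phi=\sigma_1\oplus\dots\oplus\sigma_m$ of irreducibles with $\sigma_{e+1}=\sigma_e(-1)$. Two parameters are \emph{unrelated} if, for each constituent $\sigma$ of one, none of $\sigma(-1),\sigma,\sigma(1)$ occurs in the other.

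Given a chain and $d\in\mathbb Z$, we also write $d$ for the basic class of rank $\dim\phi$ and degree $d$. Thus $f_d(e)=de/m$ and $L_d=\{0<e<m:f_d(e)\in\mathbb Z\}$. Let $\mathrm r$ and $\bar{\mathrm r}$ be the left and right adjoints of the induction $\pi'\boxtimes\pi''\mapsto\pi'\times\pi''$. Both are exact. The next proposition is part of the classification in \cite{Zel,DKV,Tad}.

\begin{proposition}\label{reps}
\begin{enumerate}
\item The irreducible representations of $J_d$ whose parameter is the chain $\phi$ are the Langlands quotients $\pi_{d,\Theta}$ obtained by cutting $\phi$ at the subsets $\Theta\subset L_d$. Their common cuspidal support is obtained by cutting at all of $L_d$.
\item Let $e\in L_d\setminus\Theta$. Put $\phi'=\bigoplus_{i\le e}\sigma_i$ and $\phi''=\bigoplus_{i>e}\sigma_i$, and let $\pi',\pi''$ be the irreducible representations with these parameters determined by $\Theta$. There are non-split exact sequences
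\begin{gather*}
0\to\pi_{d,\Theta}\to\pi'\times\pi''\to\pi_{d,\Theta\cup\{e\}}\to0,\\
0\to\pi_{d,\Theta\cup\{e\}}\to\pi''\times\pi'\to\pi_{d,\Theta}\to0.
\end{gather*}
Neither $\mathrm r(\pi_{d,\Theta\cup\{e\}})$ nor $\bar{\mathrm r}(\pi_{d,\Theta})$ has a constituent with parameter $(\phi',\phi'')$.
\item A product of irreducible representations with unrelated parameters is irreducible and does not depend on the order. Every irreducible representation whose parameter is a sum of unrelated chains is such a product.
\end{enumerate}
\end{proposition}

In (2), Frobenius reciprocity gives $\Ext^*(\pi_{d,\Theta\cup\{e\}},\pi'\times\pi'')=0$. Hence the first sequence spans $\Ext^1(\pi_{d,\Theta\cup\{e\}},\pi_{d,\Theta})$.

\section{Cohomology of Rapoport--Zink Spaces and Hecke Operators}\label{cohom}

This section proves Theorem \ref{main}. The first three subsections compute Hecke operators on certain irreducible representations. In the fourth we pass to projective representations, which is what separates the groups $H^j$. The fifth treats monodromy and removes all conditions on $\rho$.

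\subsection{Sheaves on the Stack of Bundles}

We use $\Lambda$-sheaves on the stack $\Bun_n=\Bun_G$ of \cite{FS}, with the six operations as in \cite{HHS}. We need the following facts.

(F1) Let $\iota_{b!}\pi$ be the extension by zero of $\pi\otimes\delta_b^{1/2}[-d_b]$ from the stratum of $\cE_b$. Let $\iota_b^*$ be the correspondingly normalized stalk and $\iota_{b\sharp}$ its left adjoint. The functor $\iota_{b!}$ is fully faithful, and equals $\iota_{b\sharp}$ for basic $b$. See \cite[\S1.1]{Han1}.

(F2) Let $Y'*Y''$ be the normalized Eisenstein series. It is the compactly supported direct image, from the stack of exact sequences $0\to\cE'\to\cE\to\cE''\to0$, of
\[
(Y'\boxtimes Y'')\otimes|\det{}'|^{n''/2}|\det{}''|^{-n'/2}\,[n'd''-n''d'],
\]
where $n',n''$ are the ranks and $d',d''$ the degrees. This product is associative. For representations $\pi_u$ on semistable strata, $\iota_!\pi_1*\dots*\iota_!\pi_r$ is $\iota_{b!}(\pi_1\times\dots\times\pi_r)$ if the slopes are non-increasing, and $\iota_{b\sharp}(\pi_1\times\dots\times\pi_r)$ if they are non-decreasing \cite[\S4]{HI}, \cite[\S2]{HHS}. The right adjoint of the Eisenstein functor is the compactly supported constant term for the opposite parabolic \cite[Theorem 1.2.1]{HHS}.

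(F3) Quasi-coherent complexes on the stack $\mathcal X$ of $L$-parameters act on sheaves, and tautological bundles act by Hecke operators, compatibly with the Weil group \cite[\S X.1]{FS}. The ring $\cZ=\cO(\mathcal X)$ acts on $\iota_{b!}\pi$ through the Bernstein center of $J_b$. For irreducible $\pi$ it acts by evaluation at the parameter of $\pi$ \cite[\S\S IX.6--7]{FS}, \cite[Theorem 1.0.3]{HKW}. Call a sheaf \emph{finite} if the sum of the cohomology groups of all its stalks has finite length. Hecke operators preserve finite sheaves \cite[Theorem IX.2.2]{FS}. The operator $T$ of the standard representation raises degrees by one: the stalk of $TY$ at $\cE$ is the cohomology of $Y[n-1](\frac{n-1}2)$ on the projective space of modifications $\cE^-\subset\cE$ of colength one at a fixed point.

(F4) Put $\Phi=\iota_c^*T_{r_{-\mu}}\iota_{b!}$. For a projective representation $P$ of $J_b$ we have $H^j\Phi(P)=(H^j\otimes P)_{J_b}$. For $K\subset J_c$ compact open, $(H^j)^K$ is finitely generated over $J_b$. See \cite[\S IX.3]{FS}, and \cite[\S4]{HI} for the character $\delta_b$.

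It follows that $\Tor_i(H,\rho)$ has finite length for every subquotient $H$ of $H^j$ and irreducible $\rho$. Indeed, its $K$-invariants are finite-dimensional, and all its constituents have the parameter of $\rho$.

\begin{lemma}\label{slope}
Let $Y',Y''$ be supported on connected components with slopes $s'=d'/n'$ and $s''=d''/n''$. Put $d=d'+d''$, and let $C$ be a complex of representations of $J_d$.
\begin{enumerate}
\item The stalk $\iota_d^*(Y'*Y'')$ is zero if $s'>s''$, and is $\iota_{d'}^*Y'\times\iota_{d''}^*Y''$ if $s'=s''$.
\item The complex $R\Hom(Y'*Y'',\iota_{d!}C)$ is zero if $s'<s''$, and is $R\Hom(Y'\boxtimes Y'',\iota_!\bar{\mathrm r}C)$ if $s'=s''$.
\end{enumerate}
\end{lemma}

\begin{proof}
A semistable bundle has no subbundle of larger slope, and a subbundle of the same slope is a semistable direct summand. This proves (1). The right adjoint in (F2) integrates over subbundles of slope $s''$, so the same observation proves (2).
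\end{proof}

\subsection{Twisting by Paths}

Let $\phi=\sigma_1\oplus\dots\oplus\sigma_m$ be a sum of pairwise unrelated chains. Let $\mathfrak m\subset\cZ$ be its maximal ideal and $\widehat\cZ$ the completion. Let $\cD_\phi$ be the category of finite sheaves on which $\mathfrak m$ is nilpotent. As in \cite{Ngu}, we split Hecke operators by means of line bundles.

\begin{lemma}\label{lines}
Over $\mathcal X\otimes_\cZ\widehat\cZ$, the universal Weil--Deligne representation is $\bigoplus_i\mathcal L_i\otimes\sigma_i\chi_i$. Here $\mathcal L_i$ is a line bundle and $\chi_i$ is an unramified character with values in $1+\mathfrak m\widehat\cZ$. The monodromy is a sum over links of maps $N_e:\mathcal L_{e+1}\to\mathcal L_e$.
\end{lemma}

\begin{proof}
Decompose under inertia. On the multiplicity bundle of an irreducible inertial type, consider the smallest power of Frobenius that fixes the type. Its characteristic polynomial has coefficients in $\cZ$, and has simple roots modulo $\mathfrak m$ because the $\sigma_i$ are distinct. Hensel's lemma gives the decomposition. Any other component of the monodromy is killed by a difference of Frobenius eigenvalues that is a unit.
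\end{proof}

For a path $a$, let $Y\mapsto Y\langle a\rangle$ be the action of the direct image on $\mathcal X$ of $\bigotimes_i\mathcal L_i^{a(i)-a(i-1)}$. This functor preserves colimits, and we have commuting natural maps $N_e:Y\langle a\rangle\to Y\langle a+\one_e\rangle$. By Lemma \ref{lines},
\begin{equation}\label{split}
T_{r_{-\mu}}Y\otimes_\cZ\widehat\cZ=\bigoplus_aY\langle a\rangle\otimes V_a,\qquad N=\sum_eN_e\otimes n_e .
\end{equation}
The smooth action of $W_E$ on the $a$-th summand is its action on $V_a$, twisted by an unramified character with values in $1+\mathfrak m\widehat\cZ$.

Completion does not change objects of $\cD_\phi$, and every path occurs for some $\mu$. So the twists preserve $\cD_\phi$ and define an action of the group of paths on it by equivalences. Let $\varepsilon_i$ be the path with a single step, of height one, at $i$. Then $TY=\bigoplus_iY\langle\varepsilon_i\rangle\otimes\sigma_i$ on $\cD_\phi$. Twisting by $\omega=\sum_i(\dim\sigma_i)\varepsilon_i$ is the Hecke operator of the determinant, which tensors bundles with $\cO(1)$.

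The next lemma rests on the simplest case of the filtration of \cite{BG,Ham}.

\begin{lemma}\label{twist}
Partition the $\sigma_i$ into two sets, with sums $\phi'$ and $\phi''$. A path $a$ gives paths $a',a''$ by restriction of its steps. If $Y'\in\cD_{\phi'}$ and $Y''\in\cD_{\phi''}$, then $Y'*Y''\in\cD_\phi$ and
\[
(Y'*Y'')\langle a\rangle\cong Y'\langle a'\rangle*Y''\langle a''\rangle .
\]
If $e$ is a link of $\phi'$, the cone of $N_e$ on $Y'*Y''$ is the product of its cone on $Y'$ with $Y''$. The same holds for $\phi''$.
\end{lemma}

\begin{proof}
We first construct a $W_F$-equivariant triangle
\begin{equation}\label{leibniz}
Y'*TY''\to T(Y'*Y'')\to TY'*Y''.
\end{equation}
The middle term integrates over $\cF^-\subset\cE^-\subset\cE$, where $\cF^-$ is a subbundle of $\cE^-$ of rank $n'$. Let $\cF$ be its saturation in $\cE$, and let $D$ be the shift in (F2) for $\cF\subset\cE$. The open locus $\cF=\cF^-$ classifies $\cF\subset\cE$ together with a modification of $\cE/\cF$. Its complement is an affine bundle of rank $n''$ over the stack classifying $\cF\subset\cE$ together with a modification of $\cF$. On these two loci, the character in (F2) differs from that of $\cF\subset\cE$ by the Tate twists $(-n'/2)$ and $(n''/2)$. The total shifts and twists are therefore
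\begin{align*}
[D-n'][n-1](\tfrac{n-1}2-\tfrac{n'}2)&=[D][n''-1](\tfrac{n''-1}2),\\
[D+n''][n-1][-2n''](\tfrac{n-1}2+\tfrac{n''}2-n'')&=[D][n'-1](\tfrac{n'-1}2).
\end{align*}
Excision gives \eqref{leibniz}.

Suppose that $Y'*Y''\in\cD_\phi$. Take generalized $\sigma_i$-isotypic parts in \eqref{leibniz} for the smooth Weil action. One outer term vanishes. By the Krull--Schmidt property we may cancel $\sigma_i$, and we obtain the isomorphism for $a=\varepsilon_i$. In particular the twisted product again lies in $\cD_\phi$. The same holds for $a=-\omega$, since $*$ commutes with tensoring by $\cO(-1)$. These paths generate all paths as a monoid.

For general $Y',Y''$, tensor $Y'$ with a high power of $\cO(1)$. Then the product lies in $\cD_\phi$ by (F2) and (F3), and we can twist back. The last assertion holds because the maps in \eqref{leibniz} commute with $N$.
\end{proof}

\subsection{Twists of Steinberg Representations}

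Let $\phi$ be a chain, and put $\cA_a=(\iota_{0!}\pi_{0,\emptyset})\langle a\rangle$. By Lemma \ref{twist} and Proposition \ref{reps}(3), \emph{sheaves of this form attached to unrelated chains commute under $*$}.

For $d=0$, part (1) below is suggested by Hellmann's computation of the coherent sheaves attached to regular blocks \cite{Hel}. The rounded paths $\lfloor f_d\rfloor$ are modeled on the shuffle elements of Negu\c t \cite{Neg}.

\begin{proposition}\label{steinberg}
Let $a$ be a path and $d=a(m)$. For each link put $y_e=\beta(f_d(e))-2a(e)-1$.
\begin{enumerate}
\item If $a=\lfloor f_d\rfloor-\one_\Theta$ with $\Theta\subset L_d$, then $\cA_a\cong\iota_{d!}\pi_{d,\Theta}[-|\Theta|]$.
\item In general $\iota_d^*\cA_a$ is $\pi_{d,\{e\in L_d:\,y_e>0\}}$, placed in degree $\sum_e\max(0,y_e)$.
\item If $y_e\le0$, then $N_e:\iota_d^*\cA_a\to\iota_d^*\cA_{a+\one_e}$ is an isomorphism.
\end{enumerate}
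\end{proposition}

\begin{proof}
We use induction on $m$.

\emph{Step 1: assertion (1) holds up to a shift.} Cut $\phi$ at a link $e$ into $\phi'$ and $\phi''$. Let $Y'\in\cD_{\phi'}$ be supported on bundles of degree $d'$, and let $Y''\in\cD_{\phi''}$. We claim that
\begin{equation}\label{type}
\begin{aligned}
R\Hom(Y'*Y'',\cA_a)&=0\quad\text{if }d'\le a(e),\\
R\Hom(Y''*Y',\cA_a)&=0\quad\text{if }d'>a(e).
\end{aligned}
\end{equation}
By Lemma \ref{twist} we may assume $a=0$. Then the claim is Lemma \ref{slope}(2), together with the last sentence of Proposition \ref{reps}(2) when $d'=0$.

Now let $a$ be as in (1), so that $\lceil f_d\rceil-1\le a\le f_d$. Let $\pi$ be an irreducible representation with parameter $\phi$ on a non-basic stratum $b$ of degree $d$. It is a product of irreducible representations attached to consecutive subchains, in which neighboring subchains have different slopes. Their degrees define a polygon $f\ne f_d$ with integral vertices and the same endpoints as $f_d$. By (F2), $\iota_{b\sharp}\pi$ is the $*$-product of the corresponding sheaves, in order of non-decreasing slope. By induction, each factor is a shift of a sheaf $\cA$ for its subchain, so factors that are not neighbors commute.

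If $f-f_d$ takes a positive value, its maximum is attained at a concave vertex $e$. We can then move all factors to the right of $e$ in front of the others. Thus $\iota_{b\sharp}\pi=Y''*Y'$ with $d'=f(e)>a(e)$. Otherwise $f-f_d$ has a negative minimum at a convex vertex $e$, and $\iota_{b\sharp}\pi=Y'*Y''$ with $d'=f(e)\le a(e)$. In both cases \eqref{type} gives $R\Hom(\pi,\iota_b^*\cA_a)=0$. Hence all non-basic stalks vanish, and $\cA_a=\iota_{d!}C$ for some $C$.

Let $e\in L_d$. If $e\notin\Theta$, then \eqref{type} shows that $\bar{\mathrm r}C$ has no constituent with parameter $(\phi',\phi'')$. By exactness of $\bar{\mathrm r}$ and the first sequence in Proposition \ref{reps}(2), every constituent $\pi_{d,\Theta'}$ of $H^*(C)$ has $e\notin\Theta'$. If $e\in\Theta$, the second line of \eqref{type} and the second sequence give $e\in\Theta'$. So $\pi_{d,\Theta}$ is the only constituent.

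Let $i\le i'$ be the extreme degrees of $C$. Mapping $H^{i'}(C)$ onto $\pi_{d,\Theta}$, and then into $H^i(C)$, gives a nonzero map $C\to C[i-i']$. But $C$ has the same self-extensions as $\pi_{0,\emptyset}$. Therefore $i=i'$, the map is invertible, and $C$ is a shift of $\pi_{d,\Theta}$.

\emph{Step 2: two triangles.} Write $\cA_{-\one_e}\cong\iota_{0!}\pi_{0,\{e\}}[-u_e]$. Twisting the sequences of Proposition \ref{reps}(2) by an arbitrary path $a$ gives triangles
\begin{equation}\label{triangles}
\cA_a\to\cA_{a'}*\cA_{a''}\to\cA_{a-\one_e}[u_e],\qquad
\cA_{a-\one_e}[u_e]\to\cA_{a''}*\cA_{a'}\to\cA_a .
\end{equation}
By Lemma \ref{slope}(1),
\begin{equation}\label{moves}
\iota_d^*\cA_a\cong
\begin{cases}
\iota_d^*\cA_{a-\one_e}[u_e-1]&\text{if }a(e)>f_d(e),\\
\iota_d^*\cA_{a-\one_e}[u_e+1]&\text{if }a(e)<f_d(e).
\end{cases}
\end{equation}
We have $\varepsilon_m=\lfloor f_1\rfloor$ and $\varepsilon_e=\varepsilon_{e+1}+\one_e$. So each $\iota_1^*\cA_{\varepsilon_i}$ lies in a single degree.

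The complex $\iota_1^*T\cA_0=\bigoplus_i\iota_1^*\cA_{\varepsilon_i}\otimes\sigma_i$ is, up to shift and twist, dual to $R\Hom_{\mathrm{GL}_n(F)}(R\Gamma_c,\pi_{0,\emptyset}^\vee)$ for the Lubin--Tate tower. By \cite[Th\'eor\`eme A]{Dat}, the total cohomology of the latter realizes the Jacquet--Langlands and Langlands correspondences, monodromy included. In particular $N^{m-1}\ne0$ on it. Hence every $N_e$ is nonzero, and all the $\iota_1^*\cA_{\varepsilon_i}$ lie in the same degree. This gives $u_e=1$.

Thus $N_e:\cA_{-\one_e}\to\cA_0$ is a nonzero element of the line $\Ext^1(\pi_{0,\{e\}},\pi_{0,\emptyset})$. Up to a scalar it is the boundary map of the first triangle in \eqref{triangles}. Since $y_e\le0$ means $a(e)+1>f_d(e)$, assertion (3) follows.

\emph{Step 3: the shifts.} Write $\cA_{\lfloor f_d\rfloor}\cong\iota_{d!}\pi_{d,\emptyset}[-v_d]$. Suppose $e\in L_d\setminus\Theta$ and $a=\lfloor f_d\rfloor-\one_\Theta$. By induction, the middle term of the first triangle is a representation in degree $|\Theta|$. The outer terms are shifts of non-isomorphic irreducibles, so they also lie in degree $|\Theta|$. This proves (1) whenever $L_d\neq\emptyset$. In every case, therefore, $\cA_{\lfloor f_d\rfloor-\one_\Theta}\cong\iota_{d!}\pi_{d,\Theta}[-|\Theta|-v_d]$.

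Take $\Theta=L_d$ and $a=\lfloor f_d\rfloor-\one_{L_d}$. At each link, $a+\varepsilon_1=\lceil f_d\rceil\ge\lfloor f_{d+1}\rfloor$. By \eqref{moves}, the complex $\iota_{d+1}^*T\iota_{d!}\pi_{d,L_d}$ has a nonzero summand in degree $v_{d+1}-v_d-|L_d|$. Proposition \ref{artin} now gives $v_{d+1}\ge v_d$. Twisting by $\omega$ gives $v_{d+n}=v_d$, where $n=\dim\phi$. As $v_0=0$, all $v_d$ vanish. This proves (1).

Finally, use \eqref{moves} to move each $a(e)$ down to $\lfloor f_d(e)\rfloor$ or up to $\lceil f_d(e)\rceil-1$. Then (1) gives (2).
\end{proof}

\subsection{Separating the Degrees}

We return to $\rho=\eta_1\times\dots\times\eta_r$. In this subsection we assume that $\rho$ is \emph{in general position}, meaning that its runs are pairwise unrelated. The irreducible representations of $J_b$ with the cuspidal support of $\rho$ are the representations $\rho_\Xi$ obtained by cutting at subsets $\Xi\subset L_b$.

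Put $\Phi_a(-)=\iota_c^*((\iota_{b!}-)\langle a\rangle)$. Given $a$, call $e\in L_b$ \emph{bad} for $\Xi$ if either $w_e(a)>0$ and $e\notin\Xi$, or $w_e(a)<0$ and $e\in\Xi$.

\begin{lemma}\label{simples}
If $a$ is not balanced, then $\Phi_a(\rho_\Xi)=0$. If $a$ is balanced, the following hold.
\begin{enumerate}
\item $\Phi_a(\rho_\Xi)$ lies in the single degree $h(a)-\#\{e\text{ bad for }\Xi\}$. For $\Xi=\emptyset$ it is $\pi_{\Theta(a)}$, in degree $h(a)-|\Theta(a)\cap L_b|$.
\item If $w_e(a)\le0$, then $N_e:\Phi_a(\rho_\Xi)\to\Phi_{a+\one_e}(\rho_\Xi)$ is an isomorphism, unless $w_e(a)=0$ and $e\in\Xi$.
\item Let $I$ be induced from the cuspidal support of $\rho$ in some order, with irreducible quotient $\rho_\Xi$. If some $e$ is bad for $\Xi$, then $\Phi_a(I)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F2), Lemma \ref{twist} and Proposition \ref{steinberg}(1), the sheaf $(\iota_{b!}\rho_\Xi)\langle a\rangle[-|\Xi|]$ is the product over the runs of the sheaves $\cA_x$, where $x$ is the restriction of $\lfloor f_b\rfloor-\one_\Xi+a$. These commute, so we may order them by non-increasing slope. By Lemma \ref{slope}(1), the stalk at $c$ vanishes unless $a$ is balanced, and is then the product of the basic stalks. The number $y_e$ for $x$ is $w_e$ if $e\notin L_b$, is $w_e-1$ if $e\in L_b\setminus\Xi$, and is $w_e+1$ if $e\in\Xi$. So (1) and (2) follow from Proposition \ref{steinberg}.

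In (3), $\iota_{b!}I$ is a product of sheaves $\cA$, one for each cuspidal factor. The factor just left of $e$ precedes the factor just right of $e$ exactly when $e\in\Xi$. By commuting unrelated factors, we can put everything left of $e$ first if $e\in\Xi$, and last if $e\notin\Xi$. When $e$ is bad, the group that comes first has the larger slope after twisting by $a$. Lemma \ref{slope}(1) applies.
\end{proof}

Let $S$ be a set of links with $w_e(a)\le0$ for all $e\in S$. Let $\Phi_{a,S}$ be the total fiber of the cube formed by the functors $\Phi_{a+\one_{S'}}$, for $S'\subset S$, and the maps $N_e$. Thus $\Phi_{a,\emptyset}=\Phi_a$. Let $\mathfrak z$ be the maximal ideal of the Bernstein center of $J_b$ that kills $\rho$.

\begin{proposition}\label{onedegree}
Let $P$ be a projective representation of $J_b$. Then $H^i\Phi_{a,S}(P)_{\mathfrak z}=0$ unless $a$ is balanced and $i=h(a)$.
\end{proposition}

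\begin{proof}
Let $(M,\kappa)$ be the cuspidal support of $\rho$. Let $R=\Lambda[z_1^{\pm1},z_2^{\pm1},\dots]$ be the coordinate ring of the torus of unramified characters of $M$, with one variable for each factor, and let $\mathfrak n$ be the ideal of the trivial character. For each parabolic subgroup $Q$ with Levi factor $M$, the representation $P_Q$ induced from $\kappa\otimes R$ is a projective generator of the Bernstein block \cite[\S VI.10]{Ren}. The ring $R$ is finite over the Bernstein center. It is also finite over $\cZ$, because powers of the $z_i$ are, up to constants, eigenvalues of a power of Frobenius. The points of $R$ above $\mathfrak z$ are obtained from $\mathfrak n$ by twisting and conjugation, which only change $Q$. So it suffices to consider, for all $Q$ and $K$, the modules
\[
U_Q^i=H^i\Phi_{a,S}(P_Q)^K_{\mathfrak n}.
\]
They are finitely generated over $\widehat R_{\mathfrak n}$, by (F4) and \eqref{split} for varying $\mu$.

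For $e\in L_b$, let $t_e$ be the difference of the variables of the two cuspidal factors meeting at $e$. The $t_e$ extend to a regular sequence generating $\mathfrak n$. Taking successive cones of this sequence on $P_Q$ gives $I_Q=P_Q/\mathfrak nP_Q$. For a complex $C$ with an endomorphism $t$ we have exact sequences
\begin{equation}\label{cone}
0\to H^i(C)/t\to H^i(\mathrm{cone}(t))\to\ker\big(t\mid H^{i+1}(C)\big)\to0 .
\end{equation}
By Nakayama's lemma, $U_Q^i\ne0$ therefore implies $H^i\Phi_{a,S}(I_Q)\ne0$. By Lemma \ref{simples} we may assume that $a$ is balanced. We also see that $U_Q^*=0$ if some link is bad for the quotient of $I_Q$, since a bad link stays bad at every vertex of the cube.

Put $Z=\{e\in L_b:w_e(a)\ne0\}$. We claim that each $t_e$ with $e\in Z$ is nilpotent on $U_Q^*$. We may assume that $e$ is not bad for the quotient of $I_Q$. Choose $Q'$ so that the two factors meeting at $e$ are in the opposite order, while all other neighboring factors keep their order. Then $e$ is bad for the quotient of $I_{Q'}$, so $U^*_{Q'}=0$. The standard intertwining operator $P_Q\to P_{Q'}$ is a product of operators that transpose unrelated factors and one that transposes the factors at $e$. All are regular at $\mathfrak n$, since the factors are non-isomorphic. They are invertible over $R_{\mathfrak n}[1/t_e]$, where no reducibility occurs. This proves the claim.

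Suppose that $U^i_Q\ne0$. Use the kernel term of \eqref{cone} for the $t_e$ with $e\in Z$, and the cokernel term for the remaining parameters. We find that $\Phi_{a,S}(I_Q)$ has nonzero cohomology in degree $i-|Z|$ as well as in degree $i$. It is therefore enough to show that its cohomology lies in the interval $[h(a)-|Z|,h(a)]$.

This can be checked on the constituents $\rho_\Xi$. By Lemma \ref{simples}(2), $\Phi_{a,S}(\rho_\Xi)$ vanishes unless $S\subset\Xi$ and $w_e(a)=0$ for all $e\in S$. In that case, passing from $a$ to $a+\one_{S'}$ preserves $h$ and creates exactly $|S'|$ new bad links. Thus all the terms $\Phi_{a+\one_{S'}}(\rho_\Xi)[-|S'|]$ of the total fiber lie in the same degree as $\Phi_a(\rho_\Xi)$. That degree is in the required interval, because bad links belong to $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first prove \eqref{dual} for $\rho$ in general position. Tensoring with $\widehat\cZ$ and localizing at $\mathfrak z$ are exact operations. They do not change $\Tor_*(-,\rho)$ on subquotients of $H^j$, because $\mathfrak m$ and $\mathfrak z$ kill $\rho$. Apply \eqref{split} and Proposition \ref{onedegree} to $P=C_c^\infty(J_b)$. We see that these operations replace $H^j$ by
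\[
\bigoplus_{a\text{ balanced},\ h(a)=j}H_a\otimes V_a,\qquad H_a=H^{h(a)}\Phi_a(C_c^\infty(J_b))_{\mathfrak z}.
\]
Define $H_{a,S}$ in the same way from $\Phi_{a,S}$. By Proposition \ref{onedegree}, the spectral sequence of a finite projective resolution of $\rho$ has a single row. Hence
\begin{equation}\label{tor}
\Tor_i(H_{a,S},\rho)=H^{h(a)-i}\Phi_{a,S}(\rho).
\end{equation}
By Lemma \ref{simples}, this is $\pi_{\Theta(a)}$ if $S=\emptyset$ and $i=|\Theta(a)\cap L_b|$, and is zero otherwise.

Say that two balanced paths lie in the same \emph{box} if they have the same set $\Theta$ and agree on it. A box has the form $B=a_0+\mathbb N^\Gamma$, where $\Gamma$ is the set of links outside $\Theta$. Adding $\one_e$ with $e\in\Theta$ lowers $h$. So the displayed module and the spaces $V_{j,\Theta}$ both decompose over boxes, compatibly with monodromy. Fix a box, and let
\[
H_B=\bigoplus_{a\in B}H_a\otimes V_a,\qquad V_B=\bigoplus_{a\in B}V_a .
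\]

The maps $N_e$ between the $H_a$ need not be isomorphisms, so the monodromy filtration of $H_B$ cannot simply be read off from $V_B$. Let $\mathsf S=\Lambda[N_e:e\in\Gamma]$, and regard $\mathbf H=\bigoplus_{a\in B}H_a$ as a $B$-graded $\mathsf S$-module. For a finitely generated $B$-graded module $\mathsf M$, let $\Psi(\mathsf M)$ be the space of degree-preserving homomorphisms $\mathsf M\to\mathbf H$.

Every such $\mathsf M$ has a finite filtration whose quotients have the form $\mathsf M_{a,S}=\mathsf S/(N_e:e\in S)$, with generator in degree $a\in B$. The Koszul resolution shows that the graded $\Ext^i(\mathsf M_{a,S},\mathbf H)$ is $H^{j+i}\Phi_{a,S}(C_c^\infty(J_b))_{\mathfrak z}$. This vanishes for $i>0$, by Proposition \ref{onedegree}. Therefore $\Psi$ is exact, and $\Psi(\mathsf M_{a,S})=H_{a,S}$. By \eqref{tor},
\begin{equation}\label{rank}
\EP(\Psi(\mathsf M),\rho)=(-1)^{|\Theta\cap L_b|}\,\mathrm{rank}_{\mathsf S}(\mathsf M)\,[\pi_\Theta].
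\end{equation}

Let $\mathsf F$ be the free module whose space of generators in degree $a$ is $V_a^*$. Equip it with the endomorphism $\sum_{e\in\Gamma}N_e\otimes n_e^*$. Then $\Psi(\mathsf F)=H_B$, compatibly with monodromy. The monodromy filtration is built from kernels and images, so exactness gives $\gr_kH_B=\Psi(\gr_{-k}\mathsf F)$. Specializing all $N_e$ to $1$ is exact on graded modules and computes the rank. It takes $\gr_{-k}\mathsf F$ to $(\gr_kV_B)^*$.

Let $W_E$ act through its semisimple action on the $V_a$, and apply \eqref{rank} to each multiplicity module of $\gr_{-k}\mathsf F$. We obtain
\[
\EP(\gr_kH_B,\rho)=(-1)^{|\Theta\cap L_b|}[\pi_\Theta][\gr_kV_B].
\]
The true Weil action differs from this one by the unramified characters in \eqref{split}. They define an operator commuting with $N$ and with both actions. It is unipotent on the Tor groups, because the characters are trivial modulo $\mathfrak m$. So the class in the Grothendieck group is unaffected. Summing over boxes proves \eqref{dual} in general position.

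Now let $\rho$ be arbitrary. Twisting the $\eta_u$ independently by unramified characters gives a family $\rho_\chi$ over a torus $\mathbb T=\mathbb G_m^r$. Its members are in general position on a dense open subset. The functions $f_b,f_c,w_e$ and the maps $n_e$ do not depend on $\chi$.

Fix a compact open $K\subset J_c$, an element $x$ of the Hecke algebra of $(J_c,K)$, and $\gamma\in W_E$. The trace of $(x,\gamma)$ on the right side of \eqref{dual} for $\rho_\chi$ is a regular function of $\chi$. So is its trace on the left side. Indeed, the category of smooth representations of $J_b$ is locally noetherian and has finite global dimension. By (F4), $(\gr_kH^j)^K$ therefore has a finite resolution by finitely generated projectives, and we can lift $(x,\gamma)$ to this resolution. Tensoring with the universal family gives a bounded complex of vector bundles on $\mathbb T$ with an endomorphism. The alternating sum of its traces is the function in question.

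The two regular functions agree on a dense subset, hence at $\chi=1$. Linear independence of characters gives \eqref{dual}. \qed

\begin{remark}\label{separate}
For $\rho$ in general position, \eqref{tor} gives more. The term indexed by $\Theta$ occurs in $\Ext^i(H^j,\rho)$ for $i=|\Theta\cap L_b|$, and there are no other contributions.
\end{remark}

\section{The Conjectures of Harris and Harris--Viehmann in Each Degree (proof of Theorem \ref{HV})}\label{harris}

In this section $c=1$, the cocharacter $\mu$ is minuscule, and runs are again listed in increasing order.

\begin{proof}[Proof of Theorem \ref{HV}]
By linearity, we may assume that each $\rho_u$ is a product of essentially square integrable representations. Since $\mu$ is minuscule, $r_{-\mu}$ restricts to $\widehat M$ as the sum of the $r_{-\mu'}$ over all $M$-dominant conjugates $\mu'$, and $W_E$ permutes the summands \cite[\S4]{BM}.

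A path is balanced exactly when its restriction to each run is balanced. In that case $w_e$ depends only on the run containing $e$. Hence $h$ and $|\Theta\cap L_b|$ are sums over the factors of $M$, the representation $\pi_\Theta$ is induced from the corresponding representation of $M$, and the monodromy is the tensor product monodromy. The K\"unneth formula and Theorem \ref{main} for the factors of $M$ identify the contribution of $r_{-\mu'}$ with $I_M^G\Mant^{j,k}_{M,b',\mu'}(\boxtimes_u\rho_u)$. This is zero if $b'\notin\mathbf B(M,\mu')$, because the space is then empty.
\end{proof}

We now check that Theorem \ref{main} contains Theorem \ref{BMthm}. We claim no priority for these ungraded consequences; applications to local Shimura varieties are announced in \cite{HHS}.

\begin{corollary}\label{BMall}
The formula of Theorem \ref{BMthm} holds unconditionally, for every admissible $\pi$.
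\end{corollary}

\begin{proof}
Take the signed sum of Theorem \ref{HV} over $j,k$, with $M=M_b$, and apply \eqref{total} to $G$ and to $M_b$. The signs agree, since $d_{\mu'}+d_b=\langle2\rho_G,\mu'\rangle\equiv d_\mu\pmod 2$, where $d_{\mu'}$ is computed in $M_b$. The Tate twist for $G$ is $-\langle\rho_G,\mu\rangle$. That for $M_b$, including the effect of $\delta_b^{1/2}$, is $-\langle\rho_G,\mu'\rangle$. We obtain the Harris--Viehmann conjecture in the form of \cite[Conjecture 3.2.1]{BM}.

It remains to prove the averaging formula
\[
\sum_b\Mant_{G,b,\mu}(\mathrm{Red}_b(\pi))=[\pi][r_{-\mu}\circ LL(\pi)(-d_\mu/2)].
\]
First let $\pi$ be essentially square integrable. The sign and the modulus character in $\mathrm{Red}_b$ cancel those in \eqref{total}. The nonzero reductions correspond to concave polygons $f$ on $[0,m]$ with integral vertices. The reduction is obtained by cutting the run of $\pi$ at the set $C$ of interior vertices of $f$.

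Fix a path $a$. It is balanced for $f$ exactly when $f=-a$ on $C\cup\{m\}$. Then $\Theta(a)=\{e:-a(e)>f(e)\}$. Since $w_e$ is odd exactly for $e\notin L_b$, the total sign is $(-1)^{|\Theta(a)|}$. Let $I_S$ be induced from the essentially square integrable representations obtained by cutting at $S$. Proposition \ref{reps}(2) gives $(-1)^{|\Theta|}[\pi_\Theta]=\sum_{S'\subset\Theta}(-1)^{|S'|}[I_{C\cup S'}]$. So the coefficient of $[I_S][V_a]$ is
\[
\sum_C(-1)^{|S\setminus C|}.
\]
The sum is over those $C\subset S$ for which the polygon interpolating $-a$ at $C\cup\{0,m\}$ is strictly concave at each point of $C$, and lies strictly below $-a$ on $S\setminus C$. By Langlands's combinatorial lemma \cite[\S1.7]{LW}, it is $1$ for $S=\emptyset$ and $0$ otherwise. Thus each $V_a$ occurs with coefficient $[\pi]$.

If $\pi$ is a product of essentially square integrable representations, the geometric lemma expresses its reductions by choosing one polygon for each run independently. The coefficient of $V_a$ is the product of the coefficients for the runs, which is again $[\pi]$. Such products span the Grothendieck group.
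\end{proof}

\appendix

\section{Examples}\label{examples}

Let $G=\mathrm{GL}_4$ over $\mathbb Q_p$, let $\mu=(1,1,0,0)$ and $c=1$, and let $b$ be basic. Then $J_b=\mathrm{GL}_2(D)$ for the quaternion algebra $D$, and $H^j=H_c^{4+j}(\mathbb M,\Lambda)(2)$.

First take the twist $\rho$ of the Steinberg representation with run $1,|\cdot|,|\cdot|^2,|\cdot|^3$. Then $f_b(e)=e/2$ and $L_b=\{2\}$. The six paths give the following terms.
\[
\begin{array}{c|c|c|c|c|c}
\text{steps of }-a&(w_1,w_2,w_3)&j&\Theta&|\Theta\cap L_b|&V_a\\ \hline
0011&(-1,-2,-1)&0&\emptyset&0&\Lambda(-5)\\
0101&(-1,0,-1)&0&\emptyset&0&\Lambda(-4)\\
0110&(-1,0,1)&1&\{3\}&0&\Lambda(-3)\\
1001&(1,0,-1)&1&\{1\}&0&\Lambda(-3)\\
1010&(1,0,1)&2&\{1,3\}&0&\Lambda(-2)\\
1100&(1,2,1)&4&\{1,2,3\}&1&\Lambda(-1)
\end{array}
\]
After the twist by $(-2)$ in \eqref{total}, these are the six terms found in \cite[Appendix A]{BM}, with the same signs. The first two are joined by monodromy and have $k=\pm1$. The others have $k=0$.

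Next take $\rho=\eta\times\eta$, where $\eta$ is the character of $D^\times$ with run $1,|\cdot|$. Let $\mathrm{St}$ and $\xi$ be the special and the one-dimensional representation of $\mathrm{GL}_2(\mathbb Q_p)$ with this parameter. The nonzero values are
\begin{gather*}
\Mant^{0,0}(\rho)=[\mathrm{St}\times\mathrm{St}][\Lambda(-2)],\qquad
\Mant^{1,0}(\rho)=2[\mathrm{St}\times\xi][\Lambda(-1)],\\
\Mant^{2,0}(\rho)=[\xi\times\xi][\Lambda].
\end{gather*}

Finally, let $\rho$ be the space of locally constant functions on $\mathbb P^1(D)$, which is a product of two characters of $D^\times$. All balanced paths with $V_a\ne0$ have $h(a)\le2$, so $V_{4,\Theta}=0$ for every $\Theta$. The spaces for $M=\mathrm{GL}_2^2$ in Theorem \ref{HV} have dimension two, so their $H^4$ vanishes as well. But $\rho$ contains the constants, and the trace map on $H^8_c$ shows that $\Hom_{J_b}((H^4)^K,\rho)\neq0$. Thus neither theorem holds for the separate Ext groups.

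\section{Vanishing for Modifications of Degree One}

Here we prove the bound used to fix the shifts in Proposition \ref{steinberg}. Locating cohomology in the middle degree by Artin vanishing is a familiar method, discussed in \cite{Han2}. The description by a determinant follows that of the Lubin--Tate tower in \cite{Wei}.

\begin{proposition}\label{artin}
Let $\pi$ be an irreducible representation of $J_d$ whose cuspidal support has $l+1$ factors. Then $\iota_{d+1}^*T\iota_{d!}\pi$ has no cohomology in degrees less than $-l$.
\end{proposition}

\begin{proof}
Put $\Bbbk=\overline{\mathbb F}_p$. We have $\cE_d^\vee\otimes\cE_{d+1}\cong\cO(1/n)^n$. By \cite[Proposition II.2.5]{FS}, the determinant $\Hom(\cE_d,\cE_{d+1})\to H^0(\cO(1))$ is a map
\[
\mathrm{Spd}\,\Bbbk[[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]]\to\mathrm{Spd}\,\Bbbk[[t^{1/p^\infty}]].
\]
It is given by an element $\Delta$ of the maximal ideal. The locus $\Delta\ne0$ is exhausted by the affinoid perfectoid spaces $U_v=\{|x_i|^v\le|\Delta|\ne0\}$ over $K_0=\Bbbk((t^{1/p^\infty}))$.

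We claim that the geometric fiber of $U_v$ has no $\mathbb F_\ell$-cohomology in degrees at least $n$. Choose a polynomial $\Delta_0$ in some $p$-power roots of the $x_i$ that is congruent to $\Delta$ modulo $(x_1^{v+1},\dots,x_n^{v+1})$. Replacing $\Delta$ by $\Delta_0$ does not change $U_v$, and $\Delta/\Delta_0-1$ is topologically nilpotent on $U_v$. It follows that $U_v$ is the perfection of the hypersurface $\Delta_0=t_0$ in a closed polydisc over $\Bbbk((t_0))$. This is an affinoid of dimension at most $n-1$.

A class on the geometric fiber comes from $U_v\otimes_{K_0}K_1$ for a finite extension $K_1$. This space is finite \'etale over $U_v$, so it too is the perfection of an affinoid of dimension at most $n-1$ over $\Bbbk((t_0))$. Over an algebraically closed field, such an affinoid has no $\mathbb F_\ell$-cohomology in degrees at least $n$, by \cite[Theorem 7.3]{BhM} and \cite[Corollary 3.2.2]{Hub}. The absolute Galois group of $\bigcup_u\Bbbk((t_0^{1/\ell^u}))$ has order prime to $\ell$. Hence a class of degree at least $n$ dies after adjoining an $\ell$-power root of $\Delta_0$. This is the same as adjoining a root of $\Delta$, which only enlarges $K_1$. The claim follows.

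Fix a geometric point of the curve, cut out by a section $t$ of $\cO(1)$. Let $\mathbb M^0$ be the space of maps $\cE_d\to\cE_{d+1}$ with determinant in $\cO_F^\times t$. Let $J^0\subset J_d$ be the subgroup of elements with unit reduced norm. The tower defining $T$ is induced from $\mathbb M^0$, so
\[
\iota_{d+1}^*T\iota_{d!}\pi=R\Gamma_c(\mathbb M^0,\Lambda)[n-1]\otimes^L_{J^0}\pi .
\]
The preimage $U_v^0\subset\mathbb M^0$ of $U_v$ maps to the profinite set $\cO_F^\times$, with fibers as in the claim. So it has no $\mathbb F_\ell$-cohomology in degrees at least $n$. The same holds for $U_v^0/K$ when $K\subset J^0$ is a small pro-$p$ open subgroup. This quotient is a quasicompact separated rigid space, \'etale over $\mathbb P^{n-1}$. By Poincar\'e duality, its compactly supported cohomology vanishes below degree $n-1$, with coefficients $\mathbb Z/\ell^u$ and hence $\mathbb Z_\ell$. Taking the colimit over $v$ and $K$, we see that $R\Gamma_c(\mathbb M^0,\Lambda)[n-1]$ lies in non-negative degrees.

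By \cite[\S III.3]{SS}, $\pi$ has projective dimension $l$ among representations with its central character. Projective objects of that category restrict to projective representations of $J^0$. So the derived tensor product lies in degrees at least $-l$.
\end{proof}

\end{document}
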